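\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\gHSpin}{\mathbf{HSpin}}
\DeclareMathOperator{\gSpin}{\mathbf{Spin}}
\DeclareMathOperator{\gSO}{\mathbf{SO}}
\DeclareMathOperator{\gSL}{\mathbf{SL}}
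\DeclareMathOperator{\gGL}{\mathbf{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\wt}{wt}

\title[Half-spin groups and Serre's injectivity question]{Half-spin groups
and Serre's injectivity question for absolutely almost simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torsor, zero-cycle, half-spin group, Galois cohomology,
equivariant rational map, Hurwitz quaternions}
\subjclass[2020]{Primary 11E72; Secondary 20G15, 14L30}

\begin{document}

\begin{abstract}
We answer Serre's injectivity question for absolutely almost simple groups
in the negative. For every $m\geq1$ there is an inner form of the half-spin
group $\gHSpin_{16m}$, over a function field of characteristic zero, with a
torsor that has closed points of degree $2$ and $3$ but no rational point.
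When $m$ is even, the split group $\gHSpin_{16m}$ has two non-isomorphic
torsors that become isomorphic over a quadratic extension and over a cubic
extension.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the behaviour of torsors under field extensions of
coprime degrees. Let $G$ be an absolutely almost simple group over a field
$K$, and let $K_1$, \ldots, $K_s$ be finite extensions of $K$. Serre
\cite[\S2.4, Question~2]{Se95} asked whether the restriction map
\begin{equation}
  \label{eq:res}
  H^1(K,G)\to H^1(K_1,G)\times\cdots\times H^1(K_s,G)
\end{equation}
is injective when the greatest common divisor of the degrees is prime to the
torsion primes of $G$. When the degrees are coprime, this would mean in
particular that a $G$-torsor with a zero-cycle of degree~$1$ has a rational
point.

For coprime degrees, the kernel of \eqref{eq:res} is known to be trivial in
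many cases. Sansuc \cite{San81} proved it over number fields. In
characteristic different from~$2$, Black \cite{Bl11}, building on
Bayer-Fluckiger--Lenstra \cite{BL90}, proved it for simply connected and
adjoint classical groups and for special orthogonal groups. Bhaskhar
\cite{Bh16} dealt with all groups of type $\mathsf A$, $\mathsf B$ or
$\mathsf C$, and with quasi-split groups other than $\mathsf E_8$. Recently
Scavia \cite{Sc26} added the groups of type $\mathsf D$ whose simply
connected cover is the spin group of a quadratic form. Among absolutely
almost simple classical groups, these results leave only the half-spin groups
of orthogonal involutions on non-split algebras. We show that the answer
there is negative.

\begin{theorem}
  \label{thm:cycle}
  Let $F$ be a field of characteristic zero and let $m\geq1$. There exist a
  finitely generated regular extension $K$ of $F$, an inner form $G'$ of
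  $\gHSpin_{16m}$ over $K$, and a $G'$-torsor that has closed points of
  degree $2$ and $3$ but no $K$-point.
\end{theorem}

Injectivity can fail even when the group is split.

\begin{theorem}
  \label{thm:split}
  Let $F$ be a field of characteristic zero and let $G$ be the split group
  $\gHSpin_{16m}$ with $m$ even. There exist a finitely generated regular
  extension $K$ of $F$ and field extensions $K_2$, $K_3$ of $K$, of degree
  $2$ and $3$, such that
  \[
  H^1(K,G)\to H^1(K_2,G)\times H^1(K_3,G)
  \]
  is not injective.
\end{theorem}

The smallest groups in these two theorems have type $\mathsf D_8$ and
$\mathsf D_{16}$ respectively. Homogeneous spaces with a zero-cycle of
degree~$1$ and no rational point were found by Florence \cite{Fl04} and
Parimala \cite{Pa05}; they have nontrivial stabilizers. Gordon-Sarney and
Suresh \cite{GS18} constructed torsors with a zero-cycle of degree $d>1$ and
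no closed point of degree dividing $d$, and they asked whether such a failure
can occur, for any $d\geq1$, under an absolutely simple group.
Theorem~\ref{thm:cycle} shows that it occurs with $d=1$.
\medbreak

Both theorems come from a single geometric statement. A point of degree~$3$
on a torsor is an unordered triple of geometric points, and to produce a
rational point one needs a way of averaging them. Let $G$ be the split group
$\gHSpin_{16m}$ and let $Z\simeq\mu_2$ be its center. Put $C=Z$ if $m$ is
odd and $C=1$ if $m$ is even, embed $C$ diagonally in $G\times G$, and let
\[
\cG=\bigl((G\times G)/C\bigr)\times\fS_3.
\]
The first factor acts on $G$ by $(g,g')\cdot x=gxg'^{-1}$, and diagonally on
$G^3$. The symmetric group $\fS_3$ acts trivially on $G$ and permutes the
factors of $G^3$.

\begin{theorem}
  \label{thm:mean}
  Let $V$ be any finite-dimensional representation of $\cG$. There is no
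  $\cG$-equivariant rational map $G^3\times V\dto G$.
\end{theorem}

The method is adapted from the construction of non-rational unitary groups by
Barry and Tignol \cite{BT19}. They twist a group along a ramified quadratic
extension of a field of Laurent series. The leading coefficient of a rational
point then lies in a disconnected group, and they show that its connected
component is invariant under $R$-equivalence, up to a contribution from
elements with central square \cite[Lemma~4.3 and Th.~4.6]{BT19}. In
Section~\ref{sec:limits} we carry this out for an elementary abelian
$2$-group in place of a group of order~$2$. The components that occur are
indexed by elements of the quaternion group $Q$, and the ambiguity comes only
from elements of order~$2$. This leaves an invariant in a power of
$Q/\{\pm1\}$.

In Section~\ref{sec:examples} we apply the invariant to a hypothetical
equivariant map, at a triple with a symmetry of order~$3$. The symmetry
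forces the leading coefficient into the identity component of a certain
centralizer. We then move to a second triple, which has a symmetry of
order~$2$, and obtain an equivariant map with values in a coset of a maximal
torus. A congruence proved in Section~\ref{sec:trace} shows that this last map
cannot exist.

Some other known ideas are used along the way. The passage to fixed points of
finite abelian subgroups follows Reichstein--Youssin and Koll\'ar--Szab\'o
\cite{RY00}. Lemma~\ref{lem:limit} is a form of the Bruhat--Tits--Rousseau
boundedness theorem, as used for loop torsors in \cite{GP13}. The study of
rational maps to tori through lattices of units and divisors follows
\cite{CTS77}. The choice of $Q$ and $\fS_3$ was suggested by the locally
conjugate but non-conjugate complements in $Q\rtimes\fS_3$ of Losey and
Stonehewer \cite{LS79}.

\subsection*{Notation}
The groups $G$, $Z$, $C$ and $\cG$ keep the meaning given above, and $n=2m$.
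We view $G/C$ as the diagonal subgroup of $\cG$; it acts on $G$ by
conjugation. For a subgroup $B$ of $G/C$, we write $G^B$ for the subgroup of
$G$ that it fixes and $(G^B)^0$ for the identity component. The Lie algebra
of $G$ is $\fg$. Until Subsection~\ref{subsec:torsors}, the base field $F$ is
algebraically closed of characteristic zero.

\section{Half-spin groups and Hurwitz quaternions}
\label{sec:setup}

Let $\HH$ be the algebra of Hamilton quaternions over $\Q$. Put
\[
Q=\{\pm1,\pm i,\pm j,\pm k\},\qquad \omega=\tfrac12(1+i+j+k).
\]
Let $\cO$ be the Hurwitz order, spanned by $Q$ and $\omega$. The quaternions
whose coordinates are integers with even sum form a two-sided ideal $\fP$ of
$\cO$, and
\begin{equation}
  \label{eq:P}
  \fP\cdot\fP=2\cO,\qquad \re(\fP\cdot\fP\cdot\fP)\subset2\Z,\qquad
  q\equiv1\bmod\fP\quad\text{for $q\in Q$}.
\end{equation}

Write $\HH^n=\HH_1\oplus\cdots\oplus\HH_n$, and let $\fP_l$ be the copy of
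$\fP$ in $\HH_l$. The vectors $1$, $i$, $j$, $k$ of all the factors form a
basis $\cB$, orthonormal for $\langle x,y\rangle=\sum_l\re(x_l\bar y_l)$. The
vectors $\pm b\pm b'$, for distinct $b$, $b'\in\cB$, form a root system of
type $\mathsf D_{4n}$. Let $\Lambda$ be the lattice of vectors whose
coordinates have even sum and lie all in $\Z$ or all in $\frac12+\Z$. It is
unimodular, and it is both the character lattice and the cocharacter lattice
of a maximal torus $T$ of $G$. Since $n$ is even,
\begin{equation}
  \label{eq:Lambda}
  \Lambda\subset\cO^n,\qquad \Lambda\cap\HH_l=\fP_l,\qquad
  (a,\ldots,a)\in\Lambda\quad\text{for $a\in\cO$}.
\end{equation}

The Weyl group $W$ consists of the signed permutations of $\cB$ with an even
number of sign changes. It permutes a hyperbolic basis $(e_{\pm b})_{b\in\cB}$
of the split quadratic space of dimension $8n$. This gives a homomorphism
$W\to\gSO_{8n}\to G/Z$. For $w\in W$ we write $\dot w$ for a lift to $G$ of
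the image of $w$.

We need the following elements and subgroups of $W$.
\begin{itemize}
\item $\eps_l$ is $-1$ on $\HH_l$ and the identity on the other factors, and
  $\eps=\eps_2\eps_4\cdots\eps_n$.
\item $\Gamma_0$ is generated by the $\eps_l$ and by the left multiplications
  by elements of $Q$ on $\HH^n$. It has order $2^{n+2}$ and contains $-1$.
\item $\tau$ is the identity on $\HH_l$ for $l$ odd, and $x\mapsto jxj^{-1}$
  on $\HH_l$ for $l$ even. It has order $2$ and normalizes $\Gamma_0$. The
  group $\Gamma=\Gamma_0\cup\tau\Gamma_0$ has order $2^{n+3}$, and the
  $\eps_l$ are central in it.
\item $\sigma$ is $x\mapsto\omega x\omega^{-1}$ on each factor. It has order
  $3$ and permutes $i$, $j$, $k$ cyclically.
\end{itemize}
For $\alpha_1$, \ldots, $\alpha_n\in\HH$, let $[\alpha_1,\ldots,\alpha_n]$ be
the endomorphism of $\HH^n$ that is right multiplication by $\alpha_l$ on
$\HH_l$. These are exactly the $\Q$-linear endomorphisms commuting with
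$\Gamma_0$. Such an endomorphism has trace $4\sum_l\re\alpha_l$, and it lies
in $W$ if and only if every $\alpha_l$ is in $Q$. We abbreviate
$[\alpha,\ldots,\alpha]$ to $[\alpha]$. Note that
\begin{equation}
  \label{eq:tau}
  \tau[i]\tau^{-1}=[i]\eps.
\end{equation}

For $h=1$, \ldots, $m$, label the vectors $1$, $i$, $j$, $k$ of $\HH_{2h-1}$
and then those of $\HH_{2h}$ by the binary words $000$, $001$, \ldots, $111$,
in this order. This identifies $\cB$ with $\{0,1\}^3\times\{1,\ldots,m\}$. We
also identify the torsion subgroups of $T$ and $T/Z$ with $\HH^n/\Lambda$ and
$\HH^n/(\Lambda+\Z\cB)$. Let $A\subset T/C$ be the finite group generated by
$Z/C$ and by the vectors $\frac12\sum_{b\in I}b$, where $I\subset\cB$ is
defined by prescribing one of the three digits or by prescribing $h$. Apart
from $Z/C$, it is enough to use the generators
\begin{equation}
  \label{eq:gens}
  \bigl(\tfrac{1+i}2,\ldots,\tfrac{1+i}2\bigr),\quad
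  \bigl(\tfrac{1+j}2,\ldots,\tfrac{1+j}2\bigr),\quad
  (0,\omega,\ldots,0,\omega),\quad
  (0,\ldots,0,\omega,\omega,0,\ldots,0),
\end{equation}
where the last vector is supported on $\HH_{2h-1}\oplus\HH_{2h}$.

\begin{lemma}
  \label{lem:roots}
  Every root restricts to a character of order $2$ of $A$, so $(G^A)^0=T$. If
  $B\subset A$ is a subgroup with $A/B$ cyclic, then the root system of
  $(G^B)^0$ is a (possibly empty) sum of copies of $\mathsf A_1$.
\end{lemma}

\begin{proof}
  On the generator attached to $I$, the four roots $\pm b\pm b'$ take the
  value $-1$ if $I$ contains exactly one of $b$, $b'$, and the value $1$
  otherwise. The sets $I$ separate the points of $\cB$, which proves the
  first claim.

  Call $b$ and $b'$ equivalent if $b-b'$ is trivial on $B$. Suppose three
  distinct vectors $b$, $b'$, $b''$ are equivalent. As $A/B$ has at most one
  character of order $2$, the roots $b-b'$ and $b-b''$ agree on $A$. Then
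  $b'-b''$ is trivial on $A$, which is impossible. So each class has at most
  two elements, and a class with two elements contributes
  $\mathsf D_2=\mathsf A_1+\mathsf A_1$.
\end{proof}

\begin{lemma}
  \label{lem:commute}
  Let $\gamma\in\Gamma_0$, and let $w=[q]$ with $q\in Q$.
  \begin{enumerate}
  \item[(a)] The elements $\dot\gamma$ and $\dot w$ lie in $G^A$.
  \item[(b)] The group $A$ is fixed pointwise by $\Gamma$ and is stable under
    $\sigma$.
  \item[(c)] The elements $\dot\gamma$ and $\dot w$ commute in $G$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) We check that the vectors \eqref{eq:gens} are fixed modulo $\Lambda$.
  By \eqref{eq:P}, left or right multiplication by an element of $Q$ changes
  the first two by a vector $(a,\ldots,a)$ with $a\in\cO$, and the others by
  an element of $\fP_1\oplus\cdots\oplus\fP_n$. The element $\eps_l$ changes
  each of them by an element of $\fP_l$. Now apply \eqref{eq:Lambda}.
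  \smallbreak\noindent
  (b) The element $\tau$ fixes the second vector and changes the last ones by
  elements of $\fP_1\oplus\cdots\oplus\fP_n$. It changes the first by
  $(0,-i,\ldots,0,-i)$. This vector is always in $\Z\cB$, and it is in
  $\Lambda$ when $m$ is even. By the definition of $C$, it follows that $\tau$
  fixes $A$. The claim about $\sigma$ holds because $\sigma$ fixes $\omega$
  and $\frac{1+i}2+\frac{1+j}2+\frac{1+k}2\in\cO$.
  \smallbreak\noindent
  (c) The factors $\HH_l$ give $n$ commuting copies of $\gSpin_8$ in
  $\gSpin_{8n}$, which share the element $-1$. In $\gSpin_8$, lifts of a left
  and of a right multiplication commute up to a sign. If $\gamma$ is a left
  multiplication on $\HH^n$, the commutator we want is the $n$-th power of
  this sign, so it is trivial. If $\gamma=\eps_l$, the commutator is computed
  in the $l$-th copy of $\gSpin_8$. It is trivial because $q=\pm1$ or
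  $q^2=-1$.
\end{proof}

Finally we define two subgroups $M$, $M'$ of $G$. An \emph{$M$-block} is a
pair of elements of $\cB$ that differ only in the last digit, that is, a pair
$\{1,i\}$ or $\{j,k\}$ in one factor. An \emph{$M'$-block} is a pair that
differ only in the first digit, that is, the same basis quaternion taken in
$\HH_{2h-1}$ and in $\HH_{2h}$. Let $M$ be the connected reductive subgroup
containing $T$ whose roots are the $\pm b\pm b'$ with $\{b,b'\}$ an
$M$-block. Its Weyl group $W_M$ consists of the elements of $W$ that preserve
each $M$-block up to signs, with an even number of sign changes on it. Let
$A_M\subset A$ be the common kernel of the roots of $M$. The first two digits
and the index $h$ separate the $M$-blocks, so $M=(G^{A_M})^0$. Define $M'$,
$W_{M'}$ and $A_{M'}$ in the same way.

Let $\kappa\in W$ be the permutation $(d_1d_2d_3,h)\mapsto(d_3d_1d_2,h)$ of
$\cB$. It preserves $A$, and conjugation by $\dot\kappa$ carries $M$ to $M'$
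and $A_M$ to $A_{M'}$.

\begin{lemma}
  \label{lem:kappa}
  We have
  \[
  \kappa[i]\kappa^{-1}\in W_{M'}\,\eps,\qquad
  \kappa[j]\kappa^{-1}\in W_{M'}\,[i],\qquad
  \kappa[k]\kappa^{-1}\in W_{M'}\,[i]\eps.
  \]
\end{lemma}

\begin{proof}
  The element $[i]$ preserves each $M$-block, with one sign change. The
  elements $[j]$ and $[k]$ send each $M$-block to the one obtained by changing
  the middle digit, with an even and an odd number of sign changes
  respectively. Likewise, $\eps$ preserves each $M'$-block, with one sign
  change. The elements $[i]$ and $[i]\eps$ send each $M'$-block to the one
  obtained by changing the last digit, with an even and an odd number of sign
  changes respectively. A coset of $W_{M'}$ is determined by the permutation
  of the blocks and by these parities, and $\kappa$ moves the middle digit to
  the last place.
\end{proof}

\section{Leading coefficients of equivariant maps}
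\label{sec:limits}

In this section $Y=Y_0\times E$, where $Y_0$ is an irreducible affine variety
with trivial action of $A$, and $E$ is a finite-dimensional representation of
$A$. Let $S\subset\gGL(E)$ be the torus of automorphisms that are scalar on
each eigenspace of $A$. Thus $A$ acts on $Y$ through $S$. Let $\cN$ be a
subgroup of $\cG$ containing $A$ and the diagonal elements $\dot\gamma$ for
$\gamma\in\Gamma_0$. We assume that the action of $A$ on $Y$ extends to an
action of $\cN$ commuting with $S$, and we fix an $\cN$-equivariant rational
map
\[
f\colon Y\dto G.
\]
Embed $G$ as a closed subvariety of an affine space, and write
$f=(P_1/P_0,\ldots,P_d/P_0)$ with $P_a\in F[Y]$. Let $\Delta(P_a)$ be the
Newton polytope of $P_a$, that is, the convex hull of the characters of $S$
that occur in $P_a$. For a cocharacter $\nu$ of $S$, we regard $f(\nu(t)y)$ as
a point of $G$ over the field $F(Y)((t))$.

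\begin{lemma}
  \label{lem:limit}
  For every $\nu$, the point $f(\nu(t)y)$ lies in $G\bigl(F(Y)[[t]]\bigr)$.
\end{lemma}

\begin{proof}
  The claim is that the minimum of $\nu$ on each $\Delta(P_a)$ is at least its
  minimum on $\Delta(P_0)$. This condition on $\nu$ is closed and homogeneous,
  so we may discard finitely many hyperplanes. Write $\Ad\circ f=\Phi/P$ with
  $\Phi\in\End(\fg)\otimes F[Y]$ and $P\in F[Y]$, and assume that $\nu$
  separates the characters of $S$ occurring in $\Phi$ and $P$. Then
  \[
  \Ad f(\nu(t)y)=t^{v}\bigl(\Phi_0(y)+t\,\Phi_1(y)+\cdots\bigr),
  \]
  where $v\in\Z$ and $\Phi_0$ is nonzero and semi-invariant under $S$. Since
  $\Ad\colon G\to\gSL(\fg)$ is a finite morphism, it suffices to prove
  $v\geq0$.

  Suppose $v<0$. For general $y$, let $\fa(y)\subset\fg$ be the image of
  $\Phi_0(y)$. For $X\in\fg$, the endomorphism
  $\ad\bigl(\Phi_0(y)X+t\,\Phi_1(y)X+\cdots\bigr)$ has the same characteristic
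  polynomial as $t^{-v}\ad X$. Setting $t=0$ shows that all elements of
  $\fa(y)$ are nilpotent. Moreover, if $g$ lies in $A$ or is one of the
  $\dot\gamma$, then $\fa(gy)=\Ad(g)\,\fa(y)$. As $\fa(y)$ is unchanged when
  $S$ acts on $y$, it follows that $\fa(y)$ is stable under $A$.

  Let $\Psi$ be the set of roots $\alpha$ such that the $\alpha$-coordinate
  does not vanish on $\fa(y)$ for general $y$. Since $-1\in\Gamma_0$, we have
  $\Psi=-\Psi$. Suppose $\alpha\in\Psi$. The roots $\alpha$ and $-\alpha$
  restrict to the same character $\chi$ of $A$, so the $\chi$-eigenspace of
  $\fa(y)$ contains an element $X$ whose $\alpha$- and $(-\alpha)$-coordinates
  are both nonzero. By Lemma~\ref{lem:roots}, applied to $B=\ker\chi$, the
  element $X$ lies in a direct sum of copies of $\mathfrak{sl}_2$. Its
  component in the copy attached to $\pm\alpha$ is
  $\bigl(\begin{smallmatrix}0&a\\a'&0\end{smallmatrix}\bigr)$ with
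  $aa'\neq0$, so $X$ is not nilpotent. Hence $\Psi$ is empty. Then $\fa(y)$
  consists of nilpotent elements of the Lie algebra of $T$, so $\Phi_0=0$, a
  contradiction.
\end{proof}

We may therefore set $t=0$ and obtain a rational map $f^\nu\colon Y\dto G$,
which is again $\cN$-equivariant. The lemma says that every $\Delta(P_a)$ is
contained in $\Delta=\Delta(P_0)$. If $\Theta$ is the face of $\Delta$ on
which $\nu$ is minimal, then $f^\nu$ is obtained by keeping in each $P_a$ only
the terms whose character lies in $\Theta$. We denote it also by $f^\Theta$.
For a face $\Theta'$ of $\Theta$ we have $(f^\Theta)^{\Theta'}=f^{\Theta'}$.
In particular, if $f^\Theta$ has values in a closed subset of $G$, so does
$f^{\Theta'}$.

\begin{proposition}
  \label{prop:class}
  For each vertex $\xi$ of $\Delta$, the map $f^\xi$ has values in a coset
  $T\dot w$, where $w=[q_1,\ldots,q_n]$ with $q_l\in Q$. The image of
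  $(q_1,\ldots,q_n)$ in $(Q/\{\pm1\})^n$ does not depend on $\xi$.
\end{proposition}

\begin{proof}
  The map $f^\xi$ is invariant under $S$ and equivariant under $A$, so it has
  values in $G^A$. By Lemma~\ref{lem:roots}, this group normalizes $T$. Since
  $Y$ is irreducible, the values lie in a single coset $T\dot w$. Equivariance
  shows that $w$ commutes with $\Gamma_0$, so $w$ has the stated form.

  Any two vertices of a polytope are joined by a path of edges. It is thus
  enough to compare the elements $w$, $w'$ attached to the two ends of an edge
  $\Theta$. The lattice points of $\Theta$ differ by multiples of a single
  character of $S$. Let $B$ be the kernel of this character on $A$. Then $A/B$
  is cyclic and $f^\Theta$ is $B$-invariant. Hence $f^\Theta$ has values in one
  connected component of $G^B$, and this component contains $T\dot w$ and
  $T\dot w'$. So $w^{-1}w'$ lies in the Weyl group of $(G^B)^0$, and
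  $(w^{-1}w')^2=1$ by Lemma~\ref{lem:roots}. The only elements of $Q$ with
  square $1$ are $\pm1$, so $w$ and $w'$ have the same image in
  $(Q/\{\pm1\})^n$.
\end{proof}

We write $c(f)\in(Q/\{\pm1\})^n$ for this common image. It can be read off
from $f^\nu$ for all $\nu$ outside finitely many hyperplanes, so it depends
only on $f$. Clearly $c(f^\Theta)=c(f)$ for every face $\Theta$.

\section{A congruence for traces}
\label{sec:trace}

In this section we fix the following data:
\begin{itemize}
\item a $\Z[\Gamma]$-module $\cL$ and a submodule $U$ such that $\cL/U$ has a
  $\Z$-basis permuted by $\Gamma$;
\item a decomposition $U=U'\oplus\tau U'$, where $U'$ is a
  $\Gamma_0$-submodule identified with $\Lambda$;
\item a $\Gamma$-linear map $\wt\colon\cL\to\Lambda$ whose restriction to $U'$
  is $[1+i]$.
\end{itemize}
Note that $\cL$ is torsion-free, and that $-1\in\Gamma$ acts on $U$ as
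multiplication by $-1$. Let
\[
r=[1+j,\,1+j,\,0,\ldots,0].
\]
This endomorphism commutes with $\Gamma$, and it preserves $\Lambda$ by
\eqref{eq:Lambda}. For a $\Gamma$-linear map $\theta\colon\Lambda\to\cL$, put
\[
\psi(\theta)=\Tr(r\circ\wt\circ\,\theta)\in\Z.
\]
We will show that this integer is divisible by $16$.

\begin{lemma}
  \label{lem:units}
  If $\theta(\Lambda)\subset U$, then $\psi(\theta)\in16\Z$.
\end{lemma}

\begin{proof}
  We have $\theta=\theta'+\tau\theta'\tau^{-1}$, where
  $\theta'\colon\Lambda\to U'=\Lambda$ is $\Gamma_0$-linear. Write
  $\theta'=[\alpha_1,\ldots,\alpha_n]$. Applying $\theta'$ to
  $(1,1,0,\ldots,0)$ gives $(\alpha_1,\alpha_2,0,\ldots,0)\in\Lambda$, and
  therefore $\alpha_1+\alpha_2\in\fP$. Since $\tau$ commutes with $r$ and
  $\wt$,
  \[
  \psi(\theta)=2\Tr\bigl(r\circ[1+i]\circ\theta'\bigr)
  =8\re\bigl((\alpha_1+\alpha_2)(1+i)(1+j)\bigr).
  \]
  This lies in $16\Z$ by \eqref{eq:P}.
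\end{proof}

\begin{lemma}
  \label{lem:orbit}
  Let $\Sigma$ be a subgroup of $\Gamma$ that fixes an element $D\in\cL/U$ and
  a nonzero vector $\lambda\in\Lambda$. Then the map
  \[
  \Lambda\to\cL/U,\qquad
  x\mapsto\sum_{\gamma\in\Gamma/\Sigma}\langle x,\gamma\lambda\rangle\,\gamma D
  \]
  lifts to a $\Gamma$-linear map $\theta\colon\Lambda\to\cL$ with
  $\psi(\theta)\in16\Z$.
\end{lemma}

\begin{proof}
  Let $J=\{l\mid\lambda_l\neq0\}$, and let $\Sigma_0$ be the central subgroup
  generated by the $\eps_l$ with $l\notin J$. It fixes $\lambda$. The given map
  is unchanged if we replace $\Sigma$ by $\Sigma\Sigma_0$ and $D$ by
  $\sum_{\gamma\in\Sigma\Sigma_0/\Sigma}\gamma D$. So we may assume
  $\Sigma_0\subset\Sigma$. An element of $\Gamma_0$ acts on each factor by a
  left multiplication, so it fixes $\lambda$ only if it is the identity on
  $\HH_l$ for all $l\in J$. Hence $\Sigma\cap\Gamma_0=\Sigma_0$, and
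  \begin{equation}
    \label{eq:index}
    [\Gamma:\Sigma]=
    \begin{cases}
      2^{|J|+3}&\text{if $\Sigma=\Sigma_0$,}\\
      2^{|J|+2}&\text{otherwise.}
    \end{cases}
  \end{equation}

  We first construct a $\Sigma$-invariant lift of $D$ in $\cL\otimes\Q$. Choose
  a lift $p\in\cL$. If $\Sigma\neq\Sigma_0$, fix
  $s\in\Sigma\setminus\Sigma_0$. It exchanges $U'$ and $\tau U'$, so by adding
  an element of $U'$ to $p$ we can and do arrange that
  \[
  v=(s-1)p\in U'.
  \]
  For $l\notin J$, let $u_l=(\eps_l-1)p\in U$. Then $\eps_lu_l=-u_l$, so
  $u_l\in\fP_l\oplus\tau\fP_l$ by \eqref{eq:Lambda}. In particular $u_l$ is
  fixed by $\eps_{l'}$ for $l'\neq l$. With
  $e=\prod_{l\notin J}\frac12(1+\eps_l)$, we get
  \[
  ep=p+\tfrac12u,\qquad\text{where }u=\sum_{l\notin J}u_l\in U.
  \]
  This element is fixed by $\Sigma_0$. It is fixed by $s$ as well. Indeed
  $s^2\in\Sigma_0$, so $ev+sev=e(s^2-1)p=0$. The two terms lie in $U'\otimes\Q$
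  and $\tau U'\otimes\Q$ respectively, hence $(s-1)ep=ev=0$.

  We can now define a $\Gamma$-linear map by
  \[
  \theta(x)=\sum_{\gamma\in\Gamma/\Sigma}
  \langle x,\gamma\lambda\rangle\,\gamma\bigl(p+\tfrac12u\bigr).
  \]
  Since $-1\notin\Sigma$, the coset representatives can be chosen in pairs
  $\gamma$, $-\gamma$. The two members of a pair give the same value of
  $\langle x,\gamma\lambda\rangle\gamma u$. So $\theta$ has values in $\cL$ and
  lifts the given map. Put $\chi=\wt(p)\in\Lambda$. On $\HH^n$, the element $e$
  is an orthogonal projection that commutes with $r$ and fixes $\lambda$.
  Therefore
  \[
  \psi(\theta)=[\Gamma:\Sigma]\,\langle re\chi,\lambda\rangle
  =[\Gamma:\Sigma]\,\langle r\chi,\lambda\rangle,
  \]
  and $\langle r\chi,\lambda\rangle$ is an integer. By \eqref{eq:index}, it
  remains to show that this integer is even when $J=\{l_0\}$ has one element
  and $\Sigma\neq\Sigma_0$.

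  Let $l\neq l_0$, and let $u_l'\in\fP_l$ be the component of $u_l$ in $U'$.
  As $(s-1)u_l=(\eps_l-1)v$ lies in $U'$, the other component of $u_l$ is
  $su_l'$. Applying $\wt$ gives
  \[
  -2\chi_l=(1+s)\bigl(u_l'(1+i)\bigr).
  \]
  Here $u_l'(1+i)\in2\cO$. Also $s$ acts on $\HH_l$ by $x\mapsto qxq'$ for some
  $q$, $q'\in Q$, so $(1+s)\cO\subset\fP$ by \eqref{eq:P}. Thus
  $\chi_l\in\fP$ for all $l\neq l_0$. By \eqref{eq:Lambda} it follows that
  $\chi_{l_0}\in\fP$, and also $\lambda_{l_0}\in\fP$. Finally,
  $\langle r\chi,\lambda\rangle$ is either $0$ or
  $\re\bigl(\chi_{l_0}(1+j)\bar\lambda_{l_0}\bigr)$, which is even by
  \eqref{eq:P}.
\end{proof}

\begin{proposition}
  \label{prop:trace}
  For every $\Gamma$-linear map $\theta\colon\Lambda\to\cL$, we have
  $\psi(\theta)\in16\Z$.
\end{proposition}

\begin{proof}
  Since $\Lambda$ is unimodular, $\theta$ is given modulo $U$ by
  $x\mapsto\sum_D\langle x,\lambda_D\rangle D$. Here $D$ runs over the
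  permuted basis of $\cL/U$, the vectors $\lambda_D\in\Lambda$ are almost all
  zero, and $\lambda_{\gamma D}=\gamma\lambda_D$. Apply Lemma~\ref{lem:orbit}
  to each $\Gamma$-orbit on which $\lambda_D\neq0$, and subtract the resulting
  lifts from $\theta$. The difference has values in $U$, so
  Lemma~\ref{lem:units} applies to it.
\end{proof}

\section{Examples of torsors without rational points}
\label{sec:examples}

In the first two subsections we prove Theorem~\ref{thm:mean}. Arguing by
contradiction, we fix a $\cG$-equivariant rational map
$f\colon G^3\times V\dto G$.

We use a substitute for the exponential map. Compose the Cayley transform
$X\mapsto(1+X)(1-X)^{-1}$ with the morphism $\gSO_{8n}\to\gSpin_{8n}$ that
sends an element to the square of either of its lifts, and then project to
$G$. The result is a rational map
\[
\eta\colon\fg\dto G
\]
that commutes with conjugation. It is defined at $0$, with $\eta(0)=1$, and its
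differential at $0$ is a nonzero scalar. By equivariance, it maps the Lie
algebra of $(G^B)^0$ to $(G^B)^0$ for every $B\subset A$.

\subsection{A triple with a symmetry of order $3$}

Let $x_1\in G$ be the lift $\dot w$ of $w=[i]$, and let $x_2$, $x_3$ be its
conjugates by $\dot\sigma$ and $\dot\sigma^2$. They are lifts of $[j]$ and
$[k]$. By Lemma~\ref{lem:commute}(a) these elements lie in $G^A$, so they
normalize $M$. Put
\[
Y_M=Mx_1\times Mx_2\times Mx_3\subset G^3,
\]
and let $\cG_M$ be the group of elements of $\cG$ that centralize $A_M$ and
preserve $Y_M$.

\begin{proposition}
  \label{prop:M}
  There exist a representation $V_1$ of $\cG_M$ and a $\cG_M$-equivariant
  rational map $Y_M\times V_1\dto G$ with values in $M$.
\end{proposition}

\begin{proof}
  Write $\fg=\fm\oplus\fp$, where $\fm$ is the Lie algebra of $M$ and $\fp$ is
  the sum of the nontrivial eigenspaces of $A_M$. Let $V_1=\fp^3\oplus V$,
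  where $(g,g',\pi)\in\cG_M$ acts on $\fp^3$ through $\Ad(g')$ and the
  permutation $\pi$. Consider the rational maps
  \begin{align*}
    \varphi_1&\colon Y_M\times V_1\dto G^3\times V,&
    \bigl((y_a),(X_a),v\bigr)&\mapsto\bigl((y_a\,\eta(X_a)),v\bigr),\\
    \varphi_2&\colon\fm^3\times V_1\dto Y_M\times V_1,&
    \bigl((X'_a),v_1\bigr)&\mapsto\bigl((x_a\,\eta(X'_a)),v_1\bigr),
  \end{align*}
  where $a=1$, $2$, $3$. The first is $\cG_M$-equivariant. The map $\varphi_2$
  is \'etale at $0$ and $\varphi_1$ is \'etale at $\varphi_2(0)$, so both are
  dominant.

  Let $E=\fm^3\oplus V_1=\fg^3\oplus V$, and put
  \[
  \varphi=\varphi_1\circ\varphi_2,\qquad
  \tilde f=f\circ\varphi\colon E\dto G.
  \]
  Let $\cN$ be generated by $A$ and the $\dot\gamma$ for $\gamma\in\Gamma_0$.
  By Lemma~\ref{lem:commute}, this group centralizes $A$ and fixes each $x_a$.
  So $\tilde f$ is $\cN$-equivariant and Section~\ref{sec:limits} applies to
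  it, with $Y_0$ a point.

  We claim that $c(\tilde f)=1$. Let $\delta$ be the cocharacter
  $t\mapsto t\cdot\mathrm{id}_E$ of $S$. The differential of $\varphi$
  identifies $E$, compatibly with $A$, with the tangent space of $G^3\times V$
  at the point $z=(x_1,x_2,x_3,0)$. Write each coordinate of $f$ as a quotient
  of two functions regular at $z$. Then the corresponding coordinate of
  $\tilde f^\delta$ is the quotient of their initial forms at $z$ if these have
  the same degree, and is zero otherwise. This description does not involve
  $\varphi$, so $\tilde f^\delta$ is equivariant under the whole stabilizer of
  $z$ in $\cG$. The stabilizer contains $(\dot\sigma,\dot\sigma,\pi)$ for a
  suitable $3$-cycle $\pi$. This element normalizes $A$, hence also $S$.
  Therefore $c(\tilde f)=c(\tilde f^\delta)$ is fixed by $\sigma$. But $\sigma$
  permutes the three nontrivial elements of $Q/\{\pm1\}$ cyclically, and the
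  claim follows.

  Thus for every vertex $\xi$ of the Newton polytope, $\tilde f^\xi$ has values
  in a coset $T\dot w$ with $w=[\pm1,\ldots,\pm1]$. Each $M$-block lies in a
  single factor $\HH_l$, so $w\in W_M$ and $\tilde f^\xi$ has values in $M$.

  Let $S_M\subset S$ be the torus of automorphisms of $E$ that are scalar on
  each eigenspace of $A_M$ and trivial on $E^{A_M}$. Choose a cocharacter $\nu$
  of $S_M$ that separates the characters of $S_M$ occurring in the numerators
  and the denominator of $\tilde f$. Then $\tilde f^\nu$ is invariant under
  $S_M$. As $A_M$ acts on $E$ through $S_M$, the map $\tilde f^\nu$ has values
  in one connected component of $G^{A_M}$. Taking a vertex of the face defined
  by $\nu$, we see that this component is $M$.

  The torus $S_M$ acts trivially on $\fm^3$, and its action on $V_1$ commutes
  with $\cG_M$. Since $\varphi_2$ is dominant and commutes with $S_M$, the limit
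  \[
  (y,v_1)\mapsto\lim_{t\to0}f\bigl(\varphi_1(y,\nu(t)v_1)\bigr)
  \]
  exists as a rational map on $Y_M\times V_1$, and its pull-back by $\varphi_2$
  is $\tilde f^\nu$. It is $\cG_M$-equivariant and has values in $M$.
\end{proof}

\subsection{A triple with a symmetry of order $2$}

Put
\[
w_1=\eps,\qquad w_2=[i],\qquad w_3=[i]\eps,\qquad
Y_{M'}=M'\dot w_1\times M'\dot w_2\times M'\dot w_3.
\]
Let $\cG_{M'}$ be the group of elements of $\cG$ that centralize $A_{M'}$ and
preserve $Y_{M'}$. By Lemma~\ref{lem:kappa}, conjugation by $\dot\kappa$
carries $Y_M$ to $Y_{M'}$. So Proposition~\ref{prop:M} provides a
representation $V_1'$ of $\cG_{M'}$ and a $\cG_{M'}$-equivariant rational map
\[
f_1\colon Y_{M'}\times V_1'\dto G
\]
with values in $M'$.

Let $Y_0=T\dot w_1\times T\dot w_2\times T\dot w_3$. This time let $\cN$ be the
subgroup of $\cG$ generated by $A$, by the elements $(t,\eps(t),1)$ for
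$t\in T$, and by the elements $(\dot\gamma,\dot\gamma,\pi_\gamma)$ for
$\gamma\in\Gamma$. Here $\pi_\gamma$ is trivial if $\gamma\in\Gamma_0$, and is
the transposition $(2\,3)$ otherwise. The group $\cN$ centralizes $A$ by
Lemma~\ref{lem:commute}(b), and it preserves $Y_0$ by \eqref{eq:tau}. It is
therefore contained in $\cG_{M'}$. By Lemma~\ref{lem:commute}(a), $A$ acts
trivially on $Y_0$.

Let $\fq$ be the sum of the root spaces of $M'$, and let $\cN$ act on $\fq^3$
by the rule used above for $\fp^3$. Put $E=\fq^3\oplus V_1'$ and
$Y=Y_0\times E$. The rational map
\[
Y\dto Y_{M'}\times V_1',\qquad
\bigl((y_a),(X_a),v\bigr)\mapsto\bigl((y_a\,\eta(X_a)),v\bigr)
\]
is $\cN$-equivariant, and it is dominant because it is \'etale where all $X_a$
vanish. Compose it with $f_1$ and pass to a vertex of the Newton polytope. By
Proposition~\ref{prop:class}, we obtain an $\cN$-equivariant rational map
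\[
f_2\colon Y\dto T\dot w\subset M',\qquad w=[q_1,\ldots,q_n].
\]
Each $M'$-block has one vector in $\HH_{2h-1}$ and one in $\HH_{2h}$. Since
$w\in W_{M'}$, it follows that
\begin{equation}
  \label{eq:w}
  q_{2h-1}=q_{2h}=\pm1\qquad\text{for $h=1$, \ldots, $m$.}
\end{equation}

We now turn $f_2$ into a map of lattices. Write points of $Y_0$ as
$(t_1\dot w_1,t_2\dot w_2,t_3\dot w_3)$, and write $f_2(y)=g(y)\dot w$ with
$g\colon Y\dto T$. Let $t\in T$ act on $Y$ as $(t,\eps(t),1)$. It multiplies
$t_a$ by $t\cdot(w_a\eps)(t)^{-1}$, and $g$ by $t\cdot(w\eps)(t)^{-1}$. Say
that a nonzero rational function $p$ on $Y$ is semi-invariant of weight
$\chi\in\Lambda$ if $p(ty)=\chi(t)p(y)$. For a character $x\in\Lambda$, the
functions $x(t_a)$ and $x\circ g$ are semi-invariant, of weight
\begin{equation}
  \label{eq:weights}
  x-(w_a\eps)^{-1}x\qquad\text{and}\qquad x-(w\eps)^{-1}x
\end{equation}
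respectively. In particular $x(t_1)$ has weight $0$, and $x(t_3)$ has weight
$[1+i]x$.

Let $\cL$ be the group of semi-invariant rational functions, modulo the
constants and the functions $x(t_1)$. The weight defines a homomorphism
$\wt\colon\cL\to\Lambda$. The elements $(\dot\gamma,\dot\gamma,\pi_\gamma)$
normalize the acting torus, which contains the diagonal image of $Z$. So they
induce an action of $\Gamma$ on $\cL$, for which $\wt$ is linear. The functions
$x(t_3)$ form a $\Gamma_0$-submodule $U'\simeq\Lambda$, and the functions
$x(t_2)$ form $\tau U'$. Put $U=U'\oplus\tau U'$.

The ring $F[Y]$ is factorial, and its units are the constant multiples of the
characters in $t_1$, $t_2$, $t_3$. Since $T$ is connected, each prime
component of the divisor of a semi-invariant function is $T$-stable.
Conversely, let $p$ be an equation of a $T$-stable prime divisor. Then
$p(ty)/p(y)$ is a unit on $T\times Y$ that equals $1$ for $t=1$, so it is a
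character of $t$. Hence $\cL/U$ is the free abelian group on the $T$-stable
prime divisors of $Y$, and $\Gamma$ permutes this basis.

We are thus in the situation of Section~\ref{sec:trace}. As $f_2$ is
equivariant, the map
\[
\theta\colon\Lambda\to\cL,\qquad x\mapsto x\circ g
\]
is $\Gamma$-linear. By \eqref{eq:w} and \eqref{eq:weights}, the endomorphism
$\wt\circ\,\theta$ has the form $[0,2,\ldots]$ or $[2,0,\ldots]$. In both cases
\[
\psi(\theta)=4\re\bigl(2(1+j)\bigr)=8.
\]
This contradicts Proposition~\ref{prop:trace} and proves
Theorem~\ref{thm:mean}.\qed

\subsection{The torsors}
\label{subsec:torsors}

Now let $F$ be any field of characteristic zero. Theorem~\ref{thm:mean} holds
over $F$, because an equivariant rational map remains one over an algebraic
closure.

\begin{proof}[Proof of Theorems~\ref{thm:cycle} and \ref{thm:split}]
  Embed $\cG$ in some $\gGL_d$, and let $V$ be the space of $d\times d$
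  matrices, with $\cG$ acting by left multiplication. The open subset
  $Y=G^3\times\gGL_d$ of $G^3\times V$ is a $\cG$-torsor over a geometrically
  integral variety $Y/\cG$. Let $K$ be the function field of $Y/\cG$, and let
  $P$ be the generic fiber, which is a $\cG$-torsor over $K$.

  Let $X$ be the twist by $P$ of the $\cG$-variety $G$. Let $G'$ be the twist
  by $P$ of the group $G$, on which $(g,g',\pi)$ acts as conjugation by $g$.
  Then $G'$ is an inner form of $G$, and left multiplication makes $X$ a
  $G'$-torsor. The $K$-points of $X$ are the $\cG$-equivariant rational maps
  $Y\dto G$. So $X(K)=\varnothing$ by Theorem~\ref{thm:mean}.

  Let $\cG_1\subset\cG$ be the subgroup of index $3$ whose image in $\fS_3$
  fixes the first factor, and let $K_3$ be the function field of $Y/\cG_1$. It
  is a cubic extension of $K$. The projection of $Y$ to the first copy of $G$
  is $\cG_1$-equivariant, so $X(K_3)\neq\varnothing$.

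  Black \cite[Th.~0.2]{Bl11} has shown that, in characteristic different from
  $2$, a torsor under an absolutely simple adjoint group of classical type
  $\mathsf D$ is trivial if it becomes trivial over an extension of odd degree.
  Hence $X/Z$ has a $K$-point. Its fiber in $X$ is a $\mu_2$-torsor without
  $K$-points, so it is the spectrum of a quadratic extension $K_2$ of $K$. This
  proves Theorem~\ref{thm:cycle}.

  If $m$ is even, then $\cG=G\times G\times\fS_3$. The first two projections
  give two $G$-torsors $P_1$, $P_2$ over $K$, and $X$ is the variety of
  isomorphisms between them. So $P_1$ and $P_2$ are isomorphic over $K_2$ and
  over $K_3$, but not over $K$. This proves Theorem~\ref{thm:split}.
\end{proof}

\begin{remark}
  Neither $P_1$ nor $P_2$ is trivial, since \eqref{eq:res} has trivial kernel
  for split half-spin groups \cite{Bh16}. The parity of $m$ enters only in
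  Lemma~\ref{lem:commute}(b): for $m$ odd, $\tau$ does not fix the preimage of
  $A$ in $G$. For this reason the proof does not decide injectivity for the
  split group $\gHSpin_{16}$. It also leaves open the question for the
  exceptional types and for $\gHSpin_N$ with $N$ not divisible by $16$.
\end{remark}

\begin{thebibliography}{CTS77}

\bibitem[Bh16]{Bh16}
N.~Bhaskhar, \emph{On Serre's injectivity question and norm principle},
Comment. Math. Helv. \textbf{91} (2016), 145--161.

\bibitem[Bl11]{Bl11}
J.~Black, \emph{Zero cycles of degree one on principal homogeneous spaces},
J. Algebra \textbf{334} (2011), 232--246; arXiv:1009.4621.

\bibitem[BL90]{BL90}
E.~Bayer-Fluckiger, H.~W. Lenstra, \emph{Forms in odd degree extensions and
self-dual normal bases}, Amer. J. Math. \textbf{112} (1990), 359--373.

\bibitem[BT19]{BT19}
D.~Barry, J.-P. Tignol, \emph{Outer automorphisms of adjoint groups of type
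$\mathsf D$ and non-rational adjoint groups of outer type $\mathsf A$},
Trans. Amer. Math. Soc. \textbf{372} (2019). Numbering as in the arXiv version
of July 2018.

\bibitem[CTS77]{CTS77}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La $R$-\'equivalence sur les
tores}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 175--229.

\bibitem[Fl04]{Fl04}
M.~Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes},
Int. Math. Res. Not. (2004), no.~54, 2897--2914.

\bibitem[GP13]{GP13}
P.~Gille, A.~Pianzola, \emph{Torsors, reductive group schemes and extended
affine Lie algebras}, Mem. Amer. Math. Soc. \textbf{226} (2013), no.~1063.

\bibitem[GS18]{GS18}
R.~Gordon-Sarney, V.~Suresh, \emph{Totaro's question on zero cycles on
torsors}, Duke Math. J. \textbf{167} (2018), 385--395.

\bibitem[LS79]{LS79}
G.~O. Losey, S.~E. Stonehewer, \emph{Local conjugacy in finite soluble groups},
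Quart. J. Math. Oxford (2) \textbf{30} (1979), 183--190.

\bibitem[Pa05]{Pa05}
R.~Parimala, \emph{Homogeneous varieties---zero-cycles of degree one versus
rational points}, Asian J. Math. \textbf{9} (2005), 251--256.

\bibitem[RY00]{RY00}
Z.~Reichstein, B.~Youssin, \emph{Essential dimensions of algebraic groups and a
resolution theorem for $G$-varieties}, with an appendix by J.~Koll\'ar and
E.~Szab\'o, Canad. J. Math. \textbf{52} (2000), 1018--1056.

\bibitem[San81]{San81}
J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes
alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math.
\textbf{327} (1981), 12--80.

\bibitem[Sc26]{Sc26}
F.~Scavia, \emph{The norm principle for extended Clifford groups}, preprint
(2026), arXiv:2609.30607.

\bibitem[Se95]{Se95}
J-P. Serre, \emph{Cohomologie galoisienne: progr\`es et probl\`emes},
S\'eminaire Bourbaki, Exp.~783, Ast\'erisque \textbf{227} (1995), 229--257.

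\end{thebibliography}
\end{document}
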